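# A constant eigengap forces k clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda_1\le\lambda_2\le\cdots$ be the normalized Laplacian eigenvalues of a weighted graph. We prove that if $\lambda_{k+1}\ge(2+\varepsilon)\lambda_k$, then the graph has $k$ disjoint sets of conductance $O_\varepsilon(\sqrt{\lambda_k})$, with no dependence on $k$. The threshold $2$ is optimal. If $\lambda_{k+1}/\lambda_k$ exceeds an absolute constant, the sets can be chosen to induce expanders and to approximate the bottom eigenspace in operator norm. They then extend to a partition into exactly $k$ expanders, with optimal dependence on $k$. This answers a question of Oveis Gharan and Trevisan and justifies the eigengap heuristic for spectral clustering from the eigenvalue ratio alone.

## 1. Introduction

Let $V$ be finite, with symmetric weights $w_{xy}\ge0$ (loops allowed) and degrees $d_x=\sum_yw_{xy}>0$. Write

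$$\operatorname{vol}S=\sum_{x\in S}d_x,\qquad \partial S=w(S,V\setminus S),\qquad \phi(S)=\frac{\partial S}{\operatorname{vol}S}.$$

Let $\rho(k)$ be the minimum of $\max_i\phi(S_i)$ over $k$ disjoint nonempty sets.

Functions on $V$ carry the inner product $\langle f,g\rangle=\sum_xd_xf(x)g(x)$. The Laplacian $Lf(x)=d_x^{-1}\sum_yw_{xy}(f(x)-f(y))$ has eigenvalues $0=\lambda_1\le\dots\le\lambda_{|V|}\le2$ and energy

$$\mathcal E(f)=\langle f,Lf\rangle=\sum_{\{x,y\}}w_{xy}(f(x)-f(y))^2.$$

When $\lambda_k<\lambda_{k+1}$, let $E$ be the span of the first $k$ eigenfunctions and $Q$ the orthogonal projection onto $E$.

For $S\subseteq V$, let $\mathcal E_S$ be the energy of the edges inside $S$. Let $\gamma(S)$ be its second eigenvalue with respect to the original degrees. The *inner conductance* $\phi_{\rm in}(S)$ is the minimum of $w(A,S\setminus A)/\operatorname{vol}A$ over nonempty $A\subset S$ with $\operatorname{vol}A\le\frac12\operatorname{vol}S$. Both are $\infty$ for singletons. The letters $c,C$ denote positive absolute constants.

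### Previous results

The *eigengap heuristic* [vL] says that a jump from $\lambda_k$ to $\lambda_{k+1}$ signals $k$ clusters. The best rigorous results we know are the following.

- **Without a gap.** Lee, Oveis Gharan and Trevisan [LOT] proved $\rho(k)\le Ck^2\sqrt{\lambda_k}$. Following [LOT, LRTV, Lau], Li [Li] recently proved $\rho(k)\le C\sqrt{\lambda_k\log(k+1)}$, which is optimal in general.
- **With a gap.** For fixed $\delta>0$, [LOT] obtain $(1-O(\delta))k$ sets of conductance $O_\delta(\sqrt{\lambda_k})$ when $\lambda_{(1+\delta)k}\ge C_\delta(\log k)^2\lambda_k$. Kwok et al. [KLLOT] proved $\rho(k)\le\operatorname{poly}(k)\,\lambda_k/\sqrt{\lambda_{k+1}}$.
- **Partitions into expanders.** Oveis Gharan and Trevisan [OT] obtain a $k$-partition with inner conductance $\Omega(\lambda_{k+1}/k)$ and conductance $O(k^3\sqrt{\lambda_k})$ when $\lambda_{k+1}\ge Ck^2\sqrt{\lambda_k}$. They ask whether a constant gap between $\lambda_k$ and $\lambda_{k+1}$ suffices. With Li's inequality, their argument needs $\lambda_{k+1}\ge C\sqrt{\lambda_k\log(k+1)}$. The required ratio is then still unbounded, even for fixed $k$. Sun, Zhang and Zhou [SZZ] give fast algorithms under a gap between $\rho(k)$ and $\rho(k+1)$.
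- **Spectral clustering.** The analyses in [PSZ, MS] assume that a partition of conductance much smaller than $\lambda_{k+1}$ exists.

### New results

Throughout, $1\le k<|V|$.

**Theorem 1.** For every $\varepsilon\in(0,1]$ there is $C_\varepsilon$ such that, whenever $\lambda_{k+1}\ge(2+\varepsilon)\lambda_k$:

- (a) $\rho(k)\le C_\varepsilon\sqrt{\lambda_k}$.
- (b) There are disjointly supported $g_1,\dots,g_k:V\to[0,1]$ with $\{g_i=1\}\neq\emptyset$ and $\mathcal E(g_i)\le C_\varepsilon\lambda_k\operatorname{vol}\{g_i=1\}$.

Section 7 shows that (a) fails at every ratio below $2$, and that (b) fails at ratio exactly $2$.

**Theorem 2.** There is an absolute $\eta_0>0$ with the following property. If $\lambda_{k+1}>0$ and $\eta:=\lambda_k/\lambda_{k+1}\le\eta_0$, then there are disjoint nonempty sets $S_1,\dots,S_k$ such that:

- (a) $\phi(S_i)\le C\lambda_k/\sqrt{\lambda_{k+1}}$ and $\gamma(S_i)\ge c\lambda_{k+1}$.
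- (b) The projection $\Pi$ onto $\operatorname{span}\{1_{S_i}\}$ satisfies $\|Q-\Pi\|\le C\sqrt\eta$.
- (c) The remainder $B=V\setminus\bigcup_iS_i$ has $\operatorname{vol}B\le C\eta\operatorname{vol}V$. Every $f$ supported in $B$ has $\mathcal E(f)\ge\frac12\lambda_{k+1}\|f\|^2$.
- (d) There is a partition of $V$ into sets $P_i\supseteq S_i$ with
$$\phi_{\rm in}(P_i)\ge c\,\frac{\lambda_{k+1}}k,\qquad \phi(P_i)\le Ck\,\frac{\lambda_k}{\sqrt{\lambda_{k+1}}}.$$

Part (d) answers the question of [OT], and both of its factors $k$ are necessary. Both theorems are existence statements, and we do not optimize $C_\varepsilon$ or $\eta_0$. Standard spectral clustering recovers the sets approximately.

**Corollary 3.** In the setting of Theorem 2, embed $V$ in $\mathbb R^k$ by an orthonormal basis of $E$. Let $A_1,\dots,A_k$ be a partition into nonempty sets that is $\alpha$-approximate for $k$-means with weights $d_x$. Then, after relabelling,

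$$\frac1k\sum_i\frac{\operatorname{vol}(A_i\triangle S_i)}{\operatorname{vol}(A_i\cup S_i)}\le C\alpha\frac{\lambda_k}{\lambda_{k+1}}.$$

### Method

We use the key idea of Louis and Makarychev [LM]. They encode clusters of unknown sizes by vectors with nonnegative inner products. Squared lengths define a measure, and a spreading constraint limits each cluster to measure about one. Large total measure then forces many clusters.

The tensor square of a spectral embedding satisfies such a spreading constraint and has at most twice the energy. A gap larger than $2$ forces its Gram matrix to have large Hilbert–Schmidt norm. The rows of that matrix then form a solution with nonnegative *coordinates*, which can be rounded with no logarithmic loss. A further argument produces exactly $k$ sets.

## 2. Preliminaries

Put $\operatorname{TV}(f)=\sum_{\{x,y\}}w_{xy}|f(x)-f(y)|$. Quadratic forms of vector-valued maps are summed over coordinates. The symbol $1_S$ also denotes multiplication by the indicator of $S$. We use five standard facts.

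**(F1) Coarea.** For $h\ge0$, $\operatorname{TV}(h)=\int_0^\infty\partial\{h>t\}\,dt$. Hence a nonzero $h\ge0$ has a nonempty level set $\{h>t\}$, $t\ge0$, of conductance at most $\operatorname{TV}(h)/\langle h,1\rangle$. By Cauchy–Schwarz, $\operatorname{TV}(f^2)\le\sqrt{2\mathcal E(f)}\,\|f\|$.

**(F2)** Disjointly supported functions satisfy $\mathcal E(\sum f_i)\le2\sum\mathcal E(f_i)$.

**(F3) Cheeger's inequality.** $\gamma(S)/2\le\phi_{\rm in}(S)\le\sqrt{2\gamma(S)}$.

**(F4)** Expanding each edge term gives
$$\mathcal E(\chi f)=\sum_{\{x,y\}}w_{xy}\chi(x)\chi(y)(f(x)-f(y))^2+\langle\chi f^2,L\chi\rangle.$$

**(F5) Resolvent.** For $\tau>0$,
$$R=(I+L/\tau)^{-1}=\frac{\tau}{1+\tau}\sum_{j\ge0}\Big(\frac{I-L}{1+\tau}\Big)^j$$
is a reversible Markov matrix. Thus $H=\tau(I-R)=LR$ has the quadratic form
$$\mathcal H(f)=\sum_{\{x,y\}}\tilde w_{xy}(f(x)-f(y))^2,\qquad\tilde w_{xy}=\tau d_xR(x,y)\ge0.$$
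Its eigenvalues are $\lambda_i/(1+\lambda_i/\tau)$. Moreover $LR^2\preceq H\preceq L$ and $H\preceq\tau I$.

Call a nonempty set $K$ *tight* if no nonempty subset has smaller conductance. Every nonempty set contains a tight set of no larger conductance. These sets, and the first inequality below, come from [Lau]; see also [Li].

**Lemma 4.** If $K$ is tight, $A\subseteq K$ and $S\subseteq V$, then
$$\partial A\le\phi(K)\operatorname{vol}A+2w(A,K\setminus A),\qquad \partial(S\setminus K)\le\partial S+\phi(K)\operatorname{vol}(S\cap K).$$

*Proof.* Tightness gives $\partial K-\partial(K\setminus A)\le\phi(K)\operatorname{vol}A$. For the first claim use $\partial A+\partial(K\setminus A)=\partial K+2w(A,K\setminus A)$. For the second take $A=S\cap K$ and use $\partial(S\setminus K)+\partial(K\setminus S)\le\partial S+\partial K$. ∎

## 3. Rounding nonnegative vectors

Identify a map $T:V\to\mathbb R^N$ with the operator sending $z\in\mathbb R^N$ to the function $x\mapsto T(x)\cdot z$. As in [LM], define
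$$\mu(S)=\sum_{x\in S}d_x|T(x)|^2=\operatorname{tr}(1_STT^*).$$
Note that $\mathcal E(T)=\operatorname{tr}(LTT^*)$. Our spreading constraint is $\|T\|\le1$. The next lemma follows the rounding of [LM], with threshold sets as in [KT] replacing orthogonal separators.

**Lemma 5.** Let $K$ be a disjoint union of tight sets of conductance at most $\Phi^*$, and let $B=V\setminus K$. Suppose $T$ has nonnegative coordinates, $\|T\|\le1$ and $\mu(B)>0$. Then $B$ contains at least $\mu(B)/8$ disjoint nonempty sets of conductance at most $12X/\mu(B)$, where
$$X=\sqrt{2\mathcal E(T)\mu(V)}+\Phi^*\mu(K).$$

*Proof.* Put $h_j=1_BT_j^2$ and $p=\sum_jh_j$. Remove the tight sets one at a time from each level set of $T_j^2$. Lemma 4, (F1) and Cauchy–Schwarz give $\sum_j\operatorname{TV}(h_j)\le X$.

Sample an infinite independent sequence of sets $\{h_j>t\}$, with $j$ uniform and $t$ uniform in $(0,\max p)$. Assign each vertex with $p(x)>0$ to the first set containing it. Almost surely this partitions the support of $p$ into cells. Two vertices $x,y$ of the support share a cell with probability
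$$\frac{\sum_j\min(h_j(x),h_j(y))}{\sum_j\max(h_j(x),h_j(y))}\le\frac{T(x)\cdot T(y)}{\sqrt{p(x)p(y)}}.$$
Summing over cells $A$, we get
$$\mathbb E\sum_A\mu(A)^2\le\sum_{x,y}d_xd_y\sqrt{p(x)p(y)}\;T(x)\cdot T(y)=|T^*\sqrt p|^2\le\mu(B).$$

The same two vertices are separated with probability at most $\sum_j|h_j(x)-h_j(y)|/\max(p(x),p(y))$. An edge contributes $w_{xy}|p(x)-p(y)|$ to $\sum_A\operatorname{TV}(p1_A)$, plus $2w_{xy}\min(p(x),p(y))$ if its ends are separated. Hence $\mathbb E\sum_A\operatorname{TV}(p1_A)\le3X$.

By Markov's inequality, some outcome has
$$\sum_A\mu(A)^2\le2\mu(B),\qquad\sum_A\operatorname{TV}(p1_A)\le6X.$$
The cells with $\operatorname{TV}(p1_A)\le12X\mu(A)/\mu(B)$ have total measure at least $\mu(B)/2$. By Cauchy–Schwarz there are at least $\mu(B)/8$ of them. Apply (F1) to $p1_A$ for each one. ∎

## 4. Proof of Theorem 1

Write $\lambda=\lambda_k$. If $\lambda=0$, use connected components. Otherwise set
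$$\tau=\frac{20\lambda}\varepsilon,\qquad\beta=\frac{\varepsilon^2}{80},\qquad\theta=\frac{\varepsilon^3}{16000},\qquad\delta=\frac{\beta\theta}4,$$
and take $R,H$ from (F5). The function $t/(1+t/\tau)$ is increasing and at least $t-t^2/\tau$. Evaluating at $t=(2+\varepsilon)\lambda\le3\lambda$ gives
$$\lambda_{k+1}(H)>(2+\varepsilon/2)\lambda.\tag{1}$$

### 4.1 Anchors

An integer $D\ge1$ and a number $\xi\in(0,\delta]$ will be chosen in §4.4, depending only on $\varepsilon$. Put
$$\Phi=\sqrt{2\lambda/\xi},\qquad\Phi^*=(2D+1)\Phi.$$
An *anchor* is a tight set $A$ with $\phi(A)\le\Phi^*$ and $\gamma(A)\ge\Phi^2/2$.

Fix a maximal family $K_1,\dots,K_m$ of disjoint anchors, possibly empty. If $m\ge k$, part (a) holds. So assume $r:=k-m\ge1$, and put $K=\bigcup K_i$ and $B=V\setminus K$. It suffices to find $r$ disjoint subsets of $B$ of conductance $O_\varepsilon(\Phi^*)$.

**Splitting property.** *Every subset of $B$ of conductance at most $\Phi$ contains $2^D$ disjoint sets of conductance at most $\Phi^*$.*

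Indeed, take a subset of $B$ of conductance at most $(2j+1)\Phi$, with $j<D$, and pass to a tight subset of no larger conductance. By maximality it is not an anchor, so its inner conductance is less than $\Phi$ by (F3). By Lemma 4, both sides of the corresponding cut have conductance at most $(2j+3)\Phi$. Now iterate.

Let $e_i=1_{K_i}/\sqrt{\operatorname{vol}K_i}$. In this section, $\Pi$ is the projection onto the span of the $e_i$. Since $\gamma(K_i)\ge\lambda/\xi$,
$$\|(1_K-\Pi)f\|^2\le\frac\xi\lambda\sum_i\mathcal E_{K_i}(f)\le\xi\|f\|^2\qquad(f\in E).\tag{2}$$

Call $i$ *good* if $\|(I-Q)e_i\|^2\le\beta$, and *bad* otherwise. Let $s$ be the number of bad indices. For good $i$,
$$\mathcal H(e_i)\le\lambda+\tau\beta=(1+\varepsilon/4)\lambda.\tag{3}$$

### 4.2 Squaring the embedding

**Lemma 6.** Let $W\subseteq E$ be a subspace of dimension $n\ge\sigma(r+s)$, where $\sigma>0$. Suppose $\|1_Kf\|^2\le\zeta\|f\|^2$ on $W$, where $\zeta\le2\theta$. Put $b=\varepsilon^2\sigma/400$. Then $B$ contains at least $bn/8$ disjoint nonempty sets of conductance at most $12(2\sqrt\lambda+\zeta\Phi^*)/b$.

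*Proof.* **The vector solution.** Let the coordinates of $F:V\to\mathbb R^n$ be an orthonormal basis of $W$. Put
$$\Psi(x)=\frac{F(x)\otimes F(x)}{|F(x)|},$$
with $\Psi(x)=0$ where $F(x)=0$. Then $|\Psi|=|F|$. If $t$ is the cosine of the angle between $F(x)$ and $F(y)$, the inequality $1-t^2\le2(1-t)$ gives
$$|\Psi(x)-\Psi(y)|^2=(|F(x)|-|F(y)|)^2+2|F(x)||F(y)|(1-t^2)\le2|F(x)-F(y)|^2.\tag{4}$$

The operator $Y=\Psi\Psi^*$ has the nonnegative kernel $Y(x,y)=\Psi(x)\cdot\Psi(y)$. Orthonormality gives the spreading identity
$$\sum_yd_yY(x,y)|F(y)|=|F(x)|.$$
By the Schur test on the support of $F$, we have $0\preceq Y\preceq I$.

Define $T(x)=(\sqrt{d_y}\,Y(x,y))_{y\in V}$. Its coordinates are nonnegative, and $TT^*=Y^2\preceq Y$. Therefore
$$\|T\|\le1,\qquad\mu(V)\le n,\qquad\mu(K)\le\zeta n,\qquad\mathcal E(T)\le\mathcal E(\Psi)\le2\lambda n.$$
By Lemma 5 it remains to prove $\mu(B)\ge bn$.

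**Counting low eigenvalues.** For $q$ supported in $B$, define
$$\mathcal H'(q)=\sum_{\{x,y\}\subseteq B}\tilde w_{xy}(q(x)-q(y))^2+2\sum_{x\in B,\ y\in K}\tilde w_{xy}q(x)^2.$$
Let $U$ be the span of the eigenfunctions of this form with eigenvalue at most $(2+\varepsilon/2)\lambda$.

Apply $(a-a')^2\le2a^2+2a'^2$ to every edge joining two different sets among $B,K_1,\dots,K_m$. This gives
$$\mathcal H\Big(q+\sum_ia_ie_i\Big)\le\mathcal H'(q)+2\sum_ia_i^2\mathcal H(e_i).$$
By (3), the Rayleigh quotient of $H$ is at most $(2+\varepsilon/2)\lambda$ on $U\oplus\operatorname{span}\{e_i:i\text{ good}\}$. By (1), this space has dimension at most $k$. Hence $\dim U\le r+s$.

**The measure of $B$.** For a unit $f\in W$,
$$\mathcal H(1_Bf)^{1/2}\le\mathcal H(f)^{1/2}+\mathcal H(1_Kf)^{1/2}\le\sqrt\lambda+\sqrt{\tau\zeta}\le(1+\varepsilon/20)\sqrt\lambda.$$
Using (4) inside $B$, and $|\Psi|=|F|$ on its boundary, we obtain
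$$\mathcal H'(1_B\Psi)\le2\mathcal H(1_BF)\le(2+\varepsilon/4)\lambda n.$$
The coordinates of $1_B\Psi$ have total squared norm at least $(1-\zeta)n$. So the projection $P_U$ onto $U$ satisfies
$$\operatorname{tr}(P_UY)\ge\Big(1-\zeta-\frac{2+\varepsilon/4}{2+\varepsilon/2}\Big)n\ge\frac{\varepsilon n}{20}.$$
Consequently
$$\mu(B)=\operatorname{tr}(1_BY^2)\ge\operatorname{tr}(P_UY^2)\ge\frac{(\operatorname{tr}P_UY)^2}{\dim U}\ge\frac{\varepsilon^2n^2}{400(r+s)}\ge bn.\qquad∎$$

### 4.3 Bad anchors produce new sets

**Lemma 7.** There are $c_1,C_1>0$, depending on $\varepsilon$ but not on $D$ or $\xi$, such that $B$ contains at least $c_1s$ disjoint nonempty sets of conductance at most $C_1\Phi^*$.

*Proof.* Assume $s\ge1$. Note that $\sqrt\lambda\le\Phi^*$.

**Case 1: $\sum_{i\text{ bad}}\|1_BQe_i\|^2\le\delta s$.** Let $\Sigma$ be the $m\times m$ matrix $(\langle e_i,Qe_j\rangle)$, so that $0\preceq\Sigma\preceq I$. For bad $i$ we have $(I-\Sigma)_{ii}>\beta$. By (2),
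$$(\Sigma-\Sigma^2)_{ii}=\|(I-\Pi)Qe_i\|^2\le\|1_BQe_i\|^2+\xi.$$

Let $N$ be the number of eigenvalues of $\Sigma$ in $[0,\theta]$. On $[0,1]$,
$$1-t\le1_{[0,\theta]}(t)+t(1-t)/\theta.$$
Apply this to $\Sigma$ and sum the diagonal entries with bad index. We get $\beta s\le N+2\delta s/\theta$, so $N\ge\beta s/2$.

The operator $Q\Pi Q$ has the same nonzero eigenvalues as $\Sigma$. So $E$ has a subspace $W$ of dimension $k-(m-N)\ge\beta(r+s)/2$ on which $\|\Pi f\|^2\le\theta\|f\|^2$. By (2), $\|1_Kf\|^2\le2\theta\|f\|^2$ on $W$. Apply Lemma 6 with $\sigma=\beta/2$ and $\zeta=2\theta$.

**Case 2: $\sum_{i\text{ bad}}\|1_BQe_i\|^2>\delta s$.** The spectra of $R$ on $E$ and on $E^\perp$ lie, respectively, in
$$\Big[\frac1{1+\varepsilon/20},\,1\Big]\quad\text{and}\quad\Big[0,\,\frac1{1+(2+\varepsilon)\varepsilon/20}\Big].$$
These intervals are disjoint and depend only on $\varepsilon$. By Weierstrass approximation there is a polynomial $p(t)=\sum_{j\ge1}p_jt^j$, depending only on $\varepsilon$, with $\|p(R)-Q\|\le\sqrt\delta/2$.

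Put $M=\sum|p_j|$ and $\bar R=M^{-1}\sum|p_j|R^j$. Let $T$ have the nonnegative coordinates $\bar Re_i$, for $i$ bad. The operator $\bar R$ commutes with $L$, and $0\preceq\bar R\preceq R$. Hence $\|T\|\le1$, $\mu(V)\le s$ and $\mathcal E(T)\le\tau s$.

Pointwise, $|p(R)e_i|\le M\bar Re_i$. The triangle inequality therefore gives
$$\mu(B)\ge M^{-2}\sum_{i\text{ bad}}\|1_Bp(R)e_i\|^2\ge\frac{\delta s}{4M^2}.$$
Lemma 5 gives at least $\delta s/(32M^2)$ sets of conductance at most $48M^2(\sqrt{2\tau}+\Phi^*)/\delta$. ∎

### 4.4 Proof of (a)

Put $\sigma=c_1/(1+c_1)$ and $b=\varepsilon^2\sigma/400$. Choose $D$ with $2^D\ge8/b$. Then choose $\xi\in(0,\delta]$ with
$$12\big(\sqrt{2\xi}+(2D+1)\xi\big)\le b.$$
These choices depend only on $\varepsilon$, so $\Phi^*=O_\varepsilon(\sqrt\lambda)$.

If $c_1s\ge r$, Lemma 7 supplies the $r$ missing sets.

Otherwise $r\ge\sigma(r+s)$. The space $W=E\cap\ker\Pi$ has dimension at least $r$, and by (2) it satisfies Lemma 6 with $\zeta=\xi$. Since $2\sqrt\lambda=\sqrt{2\xi}\,\Phi$, we get at least $br/8$ disjoint subsets of $B$ of conductance at most $\Phi$. The splitting property turns them into at least $r$ sets of conductance at most $\Phi^*$. ∎

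### 4.5 Proof of (b)

We apply (a) to a resolvent graph, in the spirit of the graph powering in [KL]. Now take $\tau=N\lambda$ in (F5), with $N\ge20/\varepsilon$, so that (1) still holds.

The graph with weights $d_xR(x,y)$ has degrees $d_x$ and Laplacian $I-R$. Its $k$th eigenvalue is at most $1/N$, and its next eigenvalue exceeds $(2+\varepsilon/2)/N$. For $N$ large in terms of $\varepsilon$, part (a) gives disjoint nonempty sets $X_1,\dots,X_k$ with
$$\langle1_{X_i},(I-R)1_{X_i}\rangle\le\tfrac18\operatorname{vol}X_i.$$

Put $v_i=R1_{X_i}$ and $g_i=\min(1,(4v_i-2)_+)$. Since $v_i\ge0$ and $\sum v_i\le1$, the $g_i$ have disjoint supports. By Markov's inequality, $v_i\ge3/4$ on at least half the volume of $X_i$. Hence
$$\mathcal E(g_i)\le16\mathcal E(v_i)\le16\mathcal H(1_{X_i})\le2\tau\operatorname{vol}X_i\le4N\lambda\operatorname{vol}\{g_i=1\}.\qquad∎$$

## 5. Proof of Theorem 2

If $\lambda:=\lambda_k=0$, take the $k$ connected components. Otherwise, reset the notation of Section 4 and put $\tau=\lambda_{k+1}/20\le1/10$. Take $g_1,\dots,g_k$ from Theorem 1(b) with $\varepsilon=1$.

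We choose $\eta_0$ so small that each bound of the form $C\lambda$ below is less than $\tau/4$. By (F2) and the min–max principle:

> **(★)** If subspaces supported on pairwise disjoint sets have all Rayleigh quotients below $10\tau$, their dimensions sum to at most $k$.

In §§5.1–5.3 we fix $i$, write $g=g_i$, and let $\Omega$ be the support of $g$.

### 5.1 A variational problem

For $u$ supported in $\Omega$ and $Z\subseteq\Omega$, define
$$\mathcal F(u,Z)=\mathcal E(u)+2\sqrt\tau\operatorname{TV}(u)+\tau\|u-1_Z\|^2,\qquad\kappa=\min_{u,\ Z\ne\emptyset}\frac{\mathcal F(u,Z)}{\operatorname{vol}Z}.$$
We claim that $\kappa\le C\lambda$. As in [KLLOT], the point is that $g$ is nearly a step function.

The $k$ functions $(g-\frac34)_+$ and $g_j$, $j\ne i$, have Rayleigh quotients at most $C\lambda$. The function $h=(\min(g,\frac34-g))_+$ is supported away from all of them. By (★), $10\tau\|h\|^2\le\mathcal E(h)\le\mathcal E(g)$. So the band $N=\{\frac18\le g\le\frac58\}$ has volume at most $C\mathcal E(g)/\tau$.

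Take $u^0=\min(1,(4g-1)_+)$ and $Z^0=\{g\ge\frac12\}$. Then $\mathcal E(u^0)\le16\mathcal E(g)$ and $\|u^0-1_{Z^0}\|^2\le\operatorname{vol}N$.

If $u^0$ changes along an edge, then either the edge meets $N$ or $g$ changes along it by more than $1/2$. Such edges have total weight at most $\operatorname{vol}N+4\mathcal E(g)\le C\mathcal E(g)/\tau$. By Cauchy–Schwarz, $\operatorname{TV}(u^0)\le C\mathcal E(g)/\sqrt\tau$. Thus $\mathcal F(u^0,Z^0)\le C\mathcal E(g)\le C\lambda\operatorname{vol}Z^0$, which proves the claim.

### 5.2 The cluster and its boundary

Let $(u,Z)$ attain $\kappa$. Truncation shows that $0\le u\le1$.

The quantity $\mathcal F(u,Z')-\kappa\operatorname{vol}Z'$ is nonnegative for every $Z'\subseteq\Omega$, including the empty set, and it vanishes at $Z$. Deleting one vertex $x$ from $Z$ therefore gives $\tau(2u(x)-1)+\kappa\ge0$. Since $\kappa\le\tau/4$, we have $u\ge3/8$ on $Z$. Define
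$$S=\{u>\tfrac14\},\qquad\chi=(u-\tfrac14)_+.$$
Then $Z\subseteq S\subseteq\Omega$, and $\chi\ge1/8$ on $Z$.

Optimality in $u$ provides subgradients $s_{xy}=-s_{yx}\in[-1,1]$, equal to the sign of $u(x)-u(y)$ when that is nonzero, such that the flow
$$J_{xy}=w_{xy}\big(u(x)-u(y)+\sqrt\tau\,s_{xy}\big)$$
satisfies
$$\sum_yJ_{xy}=\tau d_x(1_Z(x)-u(x))\qquad\text{whenever }u(x)>0.\tag{5}$$
Set $s_{xy}=0$ when $u(x)=u(y)=0$; this does not affect (5). Note that $|J_{xy}|\le2w_{xy}$, and that $J_{xy}\ge\sqrt\tau\,w_{xy}$ for $x\in S$, $y\notin S$.

Multiplying (5) by $u(x)$ and summing gives $\tau\langle u,1_Z-u\rangle=\mathcal E(u)+\sqrt\tau\operatorname{TV}(u)$. Summing (5) over $S$ then gives
$$\sqrt\tau\,\partial S\le\sum_{x\in S,\ y\notin S}J_{xy}\le\tau\langle1_Z,1_Z-u\rangle\le\mathcal F(u,Z)\le C\lambda\operatorname{vol}S.\tag{6}$$
This is the conductance bound in (a).

### 5.3 The inner spectral gap

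Let $f$ be supported in $S$, and put $e=\mathcal E_S(f)$. Let $\psi\ge0$ be a nondecreasing function of $u$ that vanishes off $S$. On every edge,
$$s_{xy}\big(\psi(x)f(x)^2-\psi(y)f(y)^2\big)\ge-\min(\psi(x),\psi(y))\,|f(x)^2-f(y)^2|.$$
The right side vanishes unless both ends lie in $S$. Multiply (5) by $\psi f^2$, sum, and apply Cauchy–Schwarz:
$$\langle\psi f^2,Lu\rangle\le\tau\langle\psi f^2,1_Z-u\rangle+\sqrt{2\tau e}\,\|\psi f\|.\tag{7}$$

*Control on $Z$.* On $S$ we have $L\chi\le Lu$ and $\chi(1_Z-u)\le8\chi^2$. By (F4) and (7) with $\psi=\chi$,
$$\mathcal E(\chi f)\le e+8\tau\|\chi f\|^2+\sqrt{2\tau e}\,\|\chi f\|\le2e+9\tau\|\chi f\|^2.$$
By (★), applied with the $g_j$ for $j\ne i$, the form $\mathcal E$ on functions supported in $\Omega$ has at most one eigenvalue below $10\tau$. So one linear condition on $f$ ensures $\mathcal E(\chi f)\ge10\tau\|\chi f\|^2$. For such $f$,
$$\tau\|1_Zf\|^2\le64\tau\|\chi f\|^2\le128e.\tag{8}$$

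*Control on $S$.* We use $h=2-u$ as a Lyapunov function, as in [BBCG]. Let $L_S$ be the operator of $\mathcal E_S$. Since $u$ decreases along every edge leaving $S$, we have $L_Sh\ge-Lu$ on $S$.

Put $\psi=1_S/h$, which lies in $[\frac12,1]$ on $S$. Apply (F4) inside $S$ to $f=h\cdot(f/h)$, and then (7):
$$e\ge\langle\psi f^2,L_Sh\rangle\ge-\langle\psi f^2,Lu\rangle\ge\frac\tau8\|f\|^2-\tau\|1_Zf\|^2-\sqrt{2\tau e}\,\|f\|.$$
With (8), this gives $\tau\|f\|^2\le Ce$ on a subspace of codimension at most one. Hence $\gamma(S)\ge c\tau$, which proves (a).

### 5.4 The eigenspace and the remainder

Restore the index $i$. Pointwise, $|1_{S_i}-u_i|\le3|1_{Z_i}-u_i|$. Therefore
$$\|1_{S_i}-u_i\|^2\le C\eta\operatorname{vol}S_i,\qquad\mathcal E(u_i)\le C\lambda\operatorname{vol}S_i.$$

For $f=\sum a_i1_{S_i}$, put $\tilde f=\sum a_iu_i$. The sets $\Omega_i$ are disjoint, so $\|f-\tilde f\|^2\le C\eta\|f\|^2$. By (F2),
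$$\|(I-Q)\tilde f\|^2\le\mathcal E(\tilde f)/\lambda_{k+1}\le C\eta\|f\|^2.$$
Thus $\|(I-Q)\Pi\|\le C\sqrt\eta$. For projections of equal rank this norm equals $\|Q-\Pi\|$, which proves (b).

Since $(Q-\Pi)1=1_B$, we get $\operatorname{vol}B\le C\eta\operatorname{vol}V$. The $k$ functions $\chi_i$ vanish on $B$ and have Rayleigh quotients at most $64\kappa_i\le C\lambda$. So (★) gives the rest of (c).

### 5.5 Extension to a partition

As in [OT], we attach $B$ by minimizing a multiway cut. We first reweight the boundary edges by the flows. Define symmetric weights on the edges meeting $B$ by
$$w'_{xy}=w_{xy}\quad(x,y\in B),\qquad w'_{xy}=J^i_{yx}\quad(x\in B,\ y\in S_i).$$
Then $\sqrt\tau\,w\le w'\le2w$ on these edges. Summing (5) over a set $A\subseteq S_i$ gives
$$w'(A,B)\le\tau\operatorname{vol}A+2w(A,S_i\setminus A).\tag{9}$$

For $A\subseteq B$, write $\partial'A=w'(A,V\setminus A)$. We claim that
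$$\tau\operatorname{vol}A\le C\,\partial'A.\tag{10}$$

*Proof of (10).* Put $\bar u=\sum_iu_i$, $\bar s=\sum_is^i$ and $\bar J=\sum_iJ^i$. On an edge joining the supports of two different $u_i$, we have $\bar s_{xy}=0$. On any other edge, at most one index contributes. Hence
$$|\bar s_{xy}|\le1,\qquad\bar s_{xy}(\bar u(x)-\bar u(y))\ge0,\qquad|\bar J_{xy}|\le2w_{xy}.$$

If $u_j(x)=0$, then $J^j_{xy}\le0$ for all $y$. With (5), this shows that the inflow $q_x=\sum_y\bar J_{yx}$ is at least $\tau d_x\bar u(x)$ for $x\in B$. It also shows that $\bar J_{yx}\le J^i_{yx}$ for $y\in S_i$. Therefore
$$\tau\langle\bar u,1_A\rangle\le\sum_{x\in A}q_x=\sum_{x\in A,\ y\notin A}\bar J_{yx}\le2\partial'A.\tag{11}$$

Let $\omega=(\frac14-\bar u)_+$. It is supported in $B$, and on $B$ we have $\omega=\frac14-\bar u$ and $L\omega\le-L\bar u$. By (c) and (F4),
$$10\tau\|\omega1_A\|^2\le\mathcal E(\omega1_A)\le w(A,B\setminus A)+\sum_{x\in A}\omega(x)\Big(q_x+\sqrt\tau\sum_yw_{xy}\bar s_{xy}\Big).$$
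In the double sum, an edge inside $A$ contributes $\sqrt\tau\,w_{xy}\bar s_{xy}(\omega(x)-\omega(y))\le0$. The edges leaving $A$ contribute at most $\sqrt\tau\,\partial A\le\partial'A$. With (11), we get $10\tau\|\omega1_A\|^2\le4\partial'A$.

Since $\max(\bar u,\omega)\ge1/8$ on $B$, this bound and (11) prove (10). ∎

Now choose a partition with $P_i\supseteq S_i$ that minimizes the total $w'$-weight between different parts. Moving a set $A\subseteq P_i\cap B$ to another part $P_j$ cannot decrease this weight, so $w'(A,P_j)\le w'(A,P_i\setminus A)$. Hence
$$\partial'A\le k\,w'(A,P_i\setminus A)\qquad(A\subseteq P_i\cap B).\tag{12}$$

*Conductance.* Take $A=P_i\cap B$. By (12) and (6),
$$\partial P_i\le\partial S_i+\frac{\partial'A}{\sqrt\tau}\le\partial S_i+\frac{k\,w'(B,S_i)}{\sqrt\tau}\le\frac{Ck\lambda}{\sqrt\tau}\operatorname{vol}S_i.$$

*Inner conductance.* Consider a cut $(A,P_i\setminus A)$ of weight $X$. Name its sides so that $A_1=A\cap S_i$ has at most half the volume of $S_i$, and put $A_2=A\cap B$. By (a) and (F3), $\tau\operatorname{vol}A_1\le CX$. By (10), (12) and (9),
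$$\tau\operatorname{vol}A_2\le Ck\big(w'(A_2,P_i\setminus A)+w'(A_2,A_1)\big)\le Ck\,(4X+\tau\operatorname{vol}A_1).$$
Thus $X\ge c\tau\operatorname{vol}A/k$. This proves (d) and completes Theorem 2. ∎

## 6. Proof of Corollary 3

Let $\Pi_{\mathcal A}$ be the projection onto the span of the indicators of a $k$-partition $\mathcal A$. The $k$-means cost of $\mathcal A$ is
$$\|(I-\Pi_{\mathcal A})Q\|_{\rm HS}^2=\tfrac12\|\Pi_{\mathcal A}-Q\|_{\rm HS}^2.$$

Adding $B$ to the largest $S_i$ gives a partition $\mathcal A_0$ with
$$\|\Pi_{\mathcal A_0}-\Pi\|_{\rm HS}^2\le2k\operatorname{vol}B/\operatorname{vol}V\le C\eta k.$$
Also $\|Q-\Pi\|_{\rm HS}^2\le C\eta k$, because $Q-\Pi$ has rank at most $2k$. So the optimal cost is at most $C\eta k$. By the triangle inequality, the given partition satisfies
$$\Delta:=\|\Pi_{\mathcal A}-\Pi\|_{\rm HS}^2\le C\alpha\eta k.$$

Put $p_{ij}=\operatorname{vol}(S_i\cap A_j)/\operatorname{vol}S_i$ and $q_{ij}=\operatorname{vol}(S_i\cap A_j)/\operatorname{vol}A_j$. Then
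$$\sum_{i,j}p_{ij}q_{ij}=k-\Delta/2,\qquad\sum_{i,j}(p_{ij}+q_{ij}-2p_{ij}q_{ij})\le\Delta.$$
The pairs with $p_{ij},q_{ij}>1/2$ form a matching. Every other pair satisfies $pq\le p+q-2pq$. So the matched pairs contribute at least $k-3\Delta/2$ to the first sum.

For a matched pair,
$$\frac{\operatorname{vol}(S_i\cap A_j)}{\operatorname{vol}(S_i\cup A_j)}=\frac{pq}{p+q-pq}\ge pq.$$
Extend the matching to a permutation. The sum in the corollary is then at most $3\Delta/2$. ∎

## 7. Sharpness

**The threshold in Theorem 1(a).** We use the noisy cube, as in [LOT]. Let $k=n+1\ge8$ and $t=1/\ln k$. On $\{0,1\}^n$, let the random walk resample each coordinate independently with probability $t$. Then $\lambda_k=t$ and $\lambda_{k+1}=(2-t)\lambda_k$.

Among $k$ disjoint sets, one has density at most $1/k$. By hypercontractivity [O'D], a set of density $a$ has conductance at least $1-a^{t/(2-t)}$. Hence
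$$\rho(k)\ge1-e^{-1/2}>\tfrac13\sqrt{\lambda_k\ln k}.$$
So the full logarithm in Li's inequality is still needed at ratio $2-o(1)$.

**The threshold in Theorem 1(b).** On the ordinary $n$-cube with $k=n+1$, we have $\lambda_k=2/n$ and $\lambda_{k+1}=2\lambda_k$. By the logarithmic Sobolev inequality [O'D], a nonzero function whose support has density at most $1/k$ has Rayleigh quotient at least $(\ln k)/n=\frac12\lambda_k\ln k$.

**The factors $k$ in Theorem 2(d).** This example is a variant of one in [OT]. Take a star with $k\ge2$ leaves, edges of weight $t\le\min(1/k,\eta_0)$, and a loop of weight $1-t$ at each leaf. Then $\lambda_k=t$ and $\lambda_{k+1}=1+t$.

Every $k$-partition has a part with two vertices, and that part has inner conductance at most $1/k$. The part containing the centre has conductance at least $(k-1)t/2$.

## References

- [BBCG] D. Bakry, F. Barthe, P. Cattiaux, A. Guillin. A simple proof of the Poincaré inequality for a large class of probability measures. *Electron. Commun. Probab.*, 2008.
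- [KL] T. C. Kwok, L. C. Lau. Lower bounds on expansions of graph powers. APPROX 2014.
- [KLLOT] T. C. Kwok, L. C. Lau, Y. T. Lee, S. Oveis Gharan, L. Trevisan. Improved Cheeger's inequality. STOC 2013; arXiv:1301.5584.
- [KT] J. Kleinberg, É. Tardos. Approximation algorithms for classification problems with pairwise relationships. *J. ACM*, 2002.
- [Lau] L. C. Lau. Book manuscript, Section 7.7, as cited in [Li].
- [Li] Y. Li. A sharp higher-order Cheeger inequality. arXiv:2609.35369, 2026.
- [LM] A. Louis, K. Makarychev. Approximation algorithm for sparsest $k$-partitioning. SODA 2014.
- [LOT] J. R. Lee, S. Oveis Gharan, L. Trevisan. Multi-way spectral partitioning and higher-order Cheeger inequalities. *J. ACM*, 2014; arXiv:1111.1055.
- [LRTV] A. Louis, P. Raghavendra, P. Tetali, S. Vempala. Many sparse cuts via higher eigenvalues. STOC 2012; arXiv:1111.0965.
- [MS] P. Macgregor, H. Sun. A tighter analysis of spectral clustering, and beyond. arXiv:2208.01724.
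- [O'D] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [OT] S. Oveis Gharan, L. Trevisan. Partitioning into expanders. SODA 2014; arXiv:1309.3223.
- [PSZ] R. Peng, H. Sun, L. Zanetti. Partitioning well-clustered graphs: spectral clustering works! arXiv:1411.2021.
- [SZZ] H. Sun, Y. Zhang, Y. Zhou. Faster cluster decomposition with stronger bi-criteria guarantee. arXiv:2611.06008, 2026.
- [vL] U. von Luxburg. A tutorial on spectral clustering. *Statistics and Computing*, 2007.
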